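\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\DeclareMathOperator{\tr}{tr}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\LL{\mathfrak L}
\def\h{\mathfrak h}
\def\bC{\mathbf C}
\def\bS{\mathbf S}
\def\ii{\mathbf i}
\def\eps{\varepsilon}

\title{Surface tension of the ferroelectric six vertex model and a Maxwell relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the surface tension of the stochastic six vertex model at every slope. Equivalently, we find the free energy of the six vertex model in arbitrary external fields throughout the ferroelectric regime $\Delta>1$. The answer is given by one linear integral equation on an arc of the circle. It governs a speed $N^2$ large deviation principle for the height function with arbitrary boundary data. The proof rests on an exact identity between the Perron--Frobenius eigenvalues of two commuting transfer matrices. This identity reduces the problem to the $q$-boson model, whose Bethe roots lie on the unit circle. As applications, we obtain the phase diagram predicted by Bukman and Shore, find the $5/2$ power law at its conical point, and determine the slopes for which an ergodic Gibbs measure exists.
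\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
The typical behavior of the stochastic six vertex (S6V) model of Gwa--Spohn \cite{GS92} is by now well understood. Its limit shapes and fluctuations were found in \cite{BCG16}, \cite{Agg20}, \cite{ACH24}, and Bufetov--Korotkikh \cite{BK20} gave integral formulas for the joint $q$-moments of its colored height functions. Much less is known about the weight that the model gives to an atypical shape. In a domain of size $N$ the logarithm of this weight should be $-N^2$ times the integral of a function of the local slope, called the \emph{surface tension}.

Up to external fields and symmetries, the S6V weights are the general six vertex weights with $\Delta>1$. Finding the surface tension is therefore the same problem as finding the free energy of the ferroelectric six vertex model in arbitrary horizontal and vertical fields. This problem goes back to Lieb \cite{Lie67} and Sutherland--Yang--Yang \cite{SYY67}. The solution in the physics literature, developed by Nolden \cite{Nol92} and Bukman--Shore \cite{BS95}, assumes that the Bethe roots of the leading eigenvector fill an unknown curve in the complex plane. It predicts a lens of slopes at which no pure phase exists, with a disordered phase on each side.

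Rigorous computations in two fields exist for dimers (Cohn--Kenyon--Propp \cite{CKP01}) and for the five vertex model (de Gier--Kenyon--Watson \cite{dGKW21}). Very recently Bufetov--Obukhov \cite{BO26} carried one out at the ice point, where $\Delta=1/2$; see also \cite{Buf26}. Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DKKMT22} treated $\Delta<1$ in the case of real Bethe roots. For $\Delta>1$, Aggarwal \cite{Agg22} proved that there is no pure phase inside the lens. Das--Liao--Mucciconi \cite{DLM24} found the speed $N^2$ deviations of the S6V height function at one point, for step boundary data. To our knowledge, the surface tension in the disordered phases had not been rigorously determined for any $1<\Delta<\infty$.

We determine it for all ferroelectric weights. Our results are the following.
\begin{itemize}
\item An exact formula for the surface tension, which shows that it is analytic and strictly convex outside the lens (Theorem \ref{main}).
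\item A large deviation principle for the whole height function of the S6V model, and a variational principle for fixed boundary conditions (Theorem \ref{ldp}).
\item The free energy in arbitrary fields, the behavior at the conical point, and the existence of a pure phase at every slope outside the lens (Section \ref{secPhase}).
\end{itemize}

We never locate the Bethe roots of the six vertex model. We use instead the $q$-boson model, a degeneration of the higher spin weights of \cite{BK20}. A column of $q$-boson vertices is a positive matrix that commutes with a column of six vertex weights, so the two have the same Perron--Frobenius vector. The new ingredient is Proposition \ref{maxwell}, which we call the \emph{Maxwell relation}. It equates the derivative of the six vertex eigenvalue in the field with the derivative of the $q$-boson eigenvalue in a rapidity. The $q$-boson partition function can then be evaluated by rows instead of columns. In that direction the Bethe roots lie on the unit circle and minimize a convex function, so their limit is easy to find.

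Several ingredients are known. The $q$-boson model was linked to the S6V model by Borodin--Bufetov--Wheeler \cite{BBW16}. Traces over a $q$-oscillator that commute with the six vertex transfer matrix go back to the $Q$-operators of Bazhanov--Lukyanov--Zamolodchikov \cite{BLZ99}. The Bethe ansatz for $q$-bosons was developed in \cite{BIK98}, \cite{Tsi06}, \cite{vD06}, \cite{Kor13}, and our treatment of its ground state follows that of the Bose gas in \cite{YY69}, \cite{Dor93}.

\subsection{Statement of result}
Fix $q\in(0,1)$ and $z>1$, and set
\begin{equation}\label{bb}
b_1=\frac{q(z-1)}{z-q},\qquad b_2=\frac{z-1}{z-q},\qquad \gamma=\log z,\qquad j(s)=\frac{zs}{1+(z-1)s}.
\end{equation}
A configuration is a collection of up-right paths on the square lattice, with at most one path on each edge. A vertex with no path or with two paths has weight $1$. A single path arriving from below goes straight with weight $b_1$ and turns with weight $1-b_1$. A single path arriving from the left goes straight with weight $b_2$ and turns with weight $1-b_2$. The weight of a configuration is the product of the weights of its vertices. When the paths entering a rectangle from the left and from below are prescribed, these weights form a probability measure, the \emph{S6V model}.

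We index the faces of the lattice by $\Z^2$. The \emph{height function} $h$ decreases by one when we cross an occupied vertical edge to the right, and increases by one when we cross an occupied horizontal edge upwards. For a \emph{slope} $p=(s,t)\in[0,1]^2$ put $\ell_p(X,Y)=-sX+tY$. Thus $s$ and $t$ are the densities of occupied vertical and horizontal edges. Let $Z_n(p,\delta)$ be the total weight of the height functions on $\{0,\dots,n\}^2$ with $h(0,0)=0$ and $|h-\ell_p|\le\delta n$. The \emph{surface tension} is
\[
\sigma(p)=\lim_{\delta\to0}\liminf_{n\to\infty}\left(-n^{-2}\log Z_n(p,\delta)\right).
\]

To state the formula, let
\[
K(\varphi)=\frac1{2\pi}\,\frac{1-q^2}{1-2q\cos\varphi+q^2}
\]
be the Poisson kernel. For $\theta\in(0,\pi)$ let $g_\theta$ be the unique continuous solution of
\begin{equation}\label{inteq}
g_\theta(\varphi)=1+\int_{-\theta}^{\theta}K(\varphi-\psi)\,g_\theta(\psi)\,d\psi,\qquad\varphi\in\R.
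\end{equation}
For $\alpha\in\R$ define
\begin{equation}\label{deff}
\rho=\int_{-\theta}^{\theta}g_\theta(\varphi)\frac{d\varphi}{2\pi},\qquad
\zeta=g_\theta(\theta),\qquad
f(\rho,\alpha)=\int_{\theta}^{2\pi-\theta}\log\left|1-e^{\alpha+\ii\varphi}\right|g_\theta(\varphi)\frac{d\varphi}{2\pi}.
\end{equation}
We will see that $\theta\mapsto\rho$ is an increasing bijection from $(0,\pi)$ to $(0,\infty)$, so $f$ and $\zeta$ are functions of $\rho$. They do not depend on $z$. Subscripts of $f$ and $\sigma$ denote partial derivatives. Finally, let
\[
\LL=\{(s,t):\ 0<s<1,\ j(s)<t<1\}.
\]

\begin{theo}\label{main}
The function $\sigma$ is convex and continuous on $[0,1]^2$, and it is determined as follows.

1) We have $\sigma(s,t)=0$ for $s\le t\le j(s)$, and $\sigma(t,s)=\sigma(s,t)+(t-s)\log q^{-1}$ for all $s,t$.

2) The map $(\rho,\alpha)\mapsto(s,t)$ given by
\begin{equation}\label{slopes}
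s=f_\alpha(\rho,\alpha),\qquad t=f_\alpha(\rho,\alpha+\gamma)
\end{equation}
is a real analytic diffeomorphism from $(0,\infty)\times\R$ onto $\LL$. In these coordinates
\begin{equation}\label{gradient}
\sigma_s(s,t)=-f_\rho(\rho,\alpha+\gamma),\qquad \sigma_t(s,t)=f_\rho(\rho,\alpha),
\end{equation}
\begin{equation}\label{value}
\sigma(s,t)=\int_\rho^\infty\Big(f_\rho(\rho',\alpha+\gamma)f_{\rho\alpha}(\rho',\alpha)-f_\rho(\rho',\alpha)f_{\rho\alpha}(\rho',\alpha+\gamma)\Big)d\rho'.
\end{equation}

3) On $\LL$ the function $\sigma$ is real analytic. Its Hessian is positive definite and has determinant $\pi^2/\zeta^4$.
\end{theo}

The determinant of the Hessian was computed within the physics Bethe ansatz by Noh--Kim \cite{NK96}. Its independence of the spectral parameter plays a central role in the work of Reshetikhin--Sridhar \cite{RS17}.

Call a Lipschitz function $\h$ \emph{admissible} if its slope $(-\partial_X\h,\partial_Y\h)$ lies in $[0,1]^2$ almost everywhere, and put
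\[
\E_D(\h)=\iint_D\sigma(-\partial_X\h,\partial_Y\h)\,dX\,dY.
\]
The \emph{rescaling} of a height function $h$ is $N^{-1}h(N\,\cdot)$, interpolated bilinearly. It is admissible. We use the uniform topology.

\begin{theo}\label{ldp}
1) Consider the S6V model in an $N\times N$ square with deterministic incoming paths. Assume that the rescaled height function converges to a function $\h^0$ on the left and bottom sides of $D=(0,1)^2$. Then the rescaled height function satisfies a large deviation principle with speed $N^2$. The rate is $\E_D(\h)$ for admissible $\h$ that equal $\h^0$ on these two sides, and $+\infty$ otherwise.

2) Let $D$ be a bounded open set whose boundary has zero area. Let $h_N^0$ be height functions on $\Z^2$ whose rescalings converge locally uniformly to $\h^0$. Give each height function that equals $h^0_N$ outside $ND$ the product of the weights of the vertices adjacent to a face in $ND$, and let $Z_N$ be the total weight. Then
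\[
\lim_{N\to\infty}N^{-2}\log Z_N=-\min\E_D,
\]
where the minimum is over the admissible functions equal to $\h^0$ outside $D$. Under the normalized weights, the rescaled height function satisfies a large deviation principle with speed $N^2$. The rate is $\E_D-\min\E_D$ on this set of functions, and $+\infty$ elsewhere.
\end{theo}

By color merging, the first part applies to each height function $h_{>c}$ of the homogeneous colored model of \cite{BK20}. Varadhan's lemma then gives the exponential growth rate of its joint $q$-moments with exponents of order $N$ and of either sign. We do not treat the joint deviations of several colors.

\subsection{Outline}
Section \ref{secModels} collects the facts on vertex weights and height functions that we need. In Section \ref{secVar} we prove Theorem \ref{ldp} and the first part of Theorem \ref{main}. Section \ref{secInt} studies equation \eqref{inteq}, and Section \ref{secBoson} identifies $f$ as the free energy of the $q$-boson model. The Maxwell relation is proved in Section \ref{secMaxwell}. In Section \ref{secProof} we finish the proof of Theorem \ref{main}. Section \ref{secPhase} contains the applications.

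\section{Vertex models}\label{secModels}

\subsection{Six vertex and $q$-boson weights}
We list the edges of a vertex in the order (bottom, left; top, right). The nonzero S6V weights are $R_z(0,0;0,0)=R_z(1,1;1,1)=1$ and
\[
R_z(1,0;1,0)=b_1,\quad R_z(1,0;0,1)=1-b_1,\quad R_z(0,1;0,1)=b_2,\quad R_z(0,1;1,0)=1-b_2,
\]
with $b_1,b_2$ as in \eqref{bb}. A row of rapidity $x$ and a column of rapidity $y$ meet with weights $R_{x/y}$. At $z=1$ we have $b_1=b_2=0$. So at a vertex with weights $R_1$ the right edge repeats the bottom edge, and the top edge repeats the left edge.

In the \emph{$q$-boson model} a vertical edge carries any number $m\ge0$ of paths. The nonzero weights in a row of rapidity $v$ are
\[
L_v(m,0;m,0)=L_v(m,1;m+1,0)=1,\qquad L_v(m,1;m,1)=v,\qquad L_v(m,0;m-1,1)=v(1-q^m).
\]
Regard a vertex as an operator from its incoming edges to its outgoing edges. For two lines of rapidities $x,y$ and one boson line, the Yang--Baxter equation reads
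\begin{equation}\label{YB}
L_y\,L_x\,R_{x/y}=R_{x/y}\,L_x\,L_y.
\end{equation}
Here $L_x$ acts on the boson line and the line $x$, and similarly for $L_y$. The operator $R_{x/y}$ acts on the lines $x$ and $y$, with $x$ as the row.

Equation \eqref{YB} follows from the Yang--Baxter equation for the higher spin weights in \cite[Section 2.4]{BK20} with one color. One divides each weight with an occupied right edge by minus the spin parameter, and lets that parameter tend to $0$. It can also be checked entry by entry, using only $b_1=qb_2$ and $x(1-b_2)=y(1-b_1)$.

\subsection{Ferroelectric weights}\label{secFerro}
The classical six vertex model gives weight $\mathsf a$ to a vertex with zero or two paths, weight $\mathsf b$ to a single straight path, and weight $\mathsf c$ to a single turning path. It is ferroelectric if $\Delta=(\mathsf a^2+\mathsf b^2-\mathsf c^2)/(2\mathsf{ab})>1$, that is, if $|\mathsf a-\mathsf b|>\mathsf c$. Exchanging occupied and empty horizontal edges and reflecting in a vertical axis swaps $\mathsf a$ and $\mathsf b$. So we may assume $1=\mathsf a>\mathsf b+\mathsf c$.

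The roots $b_1<b_2$ of $\xi^2-(1+\mathsf b^2-\mathsf c^2)\xi+\mathsf b^2$ then lie in $(0,1)$ and satisfy $b_1b_2=\mathsf b^2$ and $(1-b_1)(1-b_2)=\mathsf c^2$. They have the form \eqref{bb} with $q=b_1/b_2$ and $z=(1-b_1)/(1-b_2)$. Let $n_{\rm v}$ and $n_{\rm h}$ be the numbers of occupied vertical and horizontal edges. The two kinds of turns alternate along each row, so on a torus
\begin{equation}\label{gauge}
\text{S6V weight}=q^{(n_{\rm v}-n_{\rm h})/2}\times\text{classical weight}.
\end{equation}
In an $n\times n$ square the same holds up to a factor $e^{O(n)}$. Hence our results cover every ferroelectric model.

\subsection{Height functions}
For $P=(X,Y)$ and $P'=(X',Y')$ let $d(P,P')=(X'-X)_++(Y-Y')_+$. An integer valued function on $\Z^2$, or on a rectangle, is a height function if and only if
\begin{equation}\label{lip}
h(P)-h(P')\le d(P,P')\qquad\text{for all }P,P'.
\end{equation}
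The same inequality characterizes admissible functions. So the integer part of an admissible function is a height function, and so are the minimum and the maximum of two height functions.

An integer valued function that satisfies \eqref{lip} on a finite set $A$ extends to a height function on $\Z^2$. Its largest and smallest extensions are
\begin{equation}\label{ext}
h^+(P)=\min_{P'\in A}\big(h(P')+d(P,P')\big),\qquad h^-(P)=\max_{P'\in A}\big(h(P')-d(P',P)\big).
\end{equation}
For $p\in[\eta,1-\eta]^2$ we have $\ell_p(P)-\ell_p(P')\le d(P,P')-\eta|P-P'|$. This gives the following gluing property.

\begin{lem}\label{glue}
Let $\ell$ be affine with slope in $[\eta,1-\eta]^2$. For $i=1,2$ let $h_i$ be a height function with $|h_i-\ell|\le E$ on a finite set $A_i$. If the distance between $A_1$ and $A_2$ is at least $2E/\eta$, then some height function equals $h_1$ on $A_1$ and $h_2$ on $A_2$.
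\end{lem}

\section{Variational principle}\label{secVar}

The arguments of this section are of a standard kind, \emph{cf.} \cite{CKP01}, \cite{She05}. We give them because the general theorem of Lammers--Tassy \cite{LT24} assumes a monotonicity property that ferroelectric weights lack. Constants $C$ depend only on $q$ and $z$, and on the domain when there is one.

\begin{lem}\label{basic}
The function $\sigma$ is nonnegative, bounded and lower semicontinuous. It satisfies $\sigma(s,j(s))=0$ and $\sigma(t,s)=\sigma(s,t)+(t-s)\log q^{-1}$. If $p=(s,t)$ is on the boundary of $[0,1]^2$, then
\begin{equation}\label{frozen}
\sigma(p)=-(s-t)_+\log b_1-(t-s)_+\log b_2,
\end{equation}
and every height function counted in $Z_n(p,\delta)$ has weight at least $\exp(-n^2(\sigma(p)+C\delta))$.
\end{lem}

\begin{proof}
There are $4^n$ choices of incoming paths, so $Z_n\le4^n$ by stochasticity. The function $\lfloor\ell_p\rfloor$ gives $Z_n\ge e^{-Cn^2}$ for large $n$. Lower semicontinuity holds because $Z_n(p',\delta/2)\le Z_n(p,\delta)$ for $p'$ near $p$.

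If $t=j(s)$, then $s(1-t)(1-b_1)=t(1-s)(1-b_2)$. So a vertex maps independent Bernoulli inputs of densities $s,t$ to outputs with the same law. With such random incoming paths, the edges crossing any horizontal or vertical line are independent. Hence $|h-\ell_p|\le\delta n$ with probability tending to $1$, and $Z_n(p,\delta)\ge1/2$ for large $n$.

Reflection in the diagonal exchanges $s$ and $t$ and preserves the classical weight. The symmetry of $\sigma$ therefore follows from \eqref{gauge}.

Finally, let $s=0$; the other three sides are treated in the same way. Only $O(\delta n^2)$ vertical edges are occupied, and $(t+O(\delta))n^2$ horizontal edges are occupied. So every configuration has weight $b_2^{tn^2}e^{O(\delta n^2)}$. A configuration is determined by its vertical edges and its left boundary. Hence there are at most $\exp(C\delta\log(1/\delta)n^2+Cn)$ of them for small $\delta$.
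\end{proof}

Let $D$ be as in Theorem \ref{ldp}, and let $D_N$ be the set of vertices adjacent to a face in $ND$. Let $h_N$ be height functions whose rescalings converge locally uniformly to $\h$. Denote by $W_N(\delta)$ the total weight of the configurations on $D_N$ that have a height function within $\delta N$ of $h_N$. Define $W^0_N(\delta)$ in the same way, with the further requirement that the height function equals $h_N$ outside $ND$.

\begin{prop}\label{local}
For every $\delta_0>0$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}N^{-2}\log W_N(\delta)\ \le\ -\E_D(\h)\ \le\ \liminf_{N\to\infty}N^{-2}\log W^0_N(\delta_0).
\]
\end{prop}

\begin{proof}
Fix $\eps>0$. For each slope $p$ choose $\delta_p\le\eps$ such that $Z_n(p,\delta_p)\le e^{-n^2(\sigma(p)-\eps)}$ for all large $n$. If $p$ is at distance $\eta>0$ from the boundary of $[0,1]^2$, require also $\delta_p\le\eta\eps/20$.

Almost every point of $D$ is a point of differentiability of $\h$ and a Lebesgue point of the integrand of $\E_D(\h)$. By the Vitali covering theorem, we find finitely many disjoint closed squares $B_i\subset D$ of sides $r_i<\delta_0/2$, and affine functions $\ell_i$ of slopes $p_i$, such that
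\[
\Big|D\setminus\bigcup_iB_i\Big|\le\eps,\qquad \sup_{B_i}|\h-\ell_i|\le\frac{\delta_{p_i}r_i}4,\qquad \Big|\sum_ir_i^2\sigma(p_i)-\E_D(\h)\Big|\le C\eps.
\]
We ignore the rounding of $NB_i$ to the lattice.

Let $\delta<\min_i\delta_{p_i}r_i/8$. For large $N$, a configuration counted in $W_N(\delta)$ restricts on $NB_i$ to one counted in $Z_{r_iN}(p_i,\delta_{p_i})$. Each remaining vertex has six states, of weight at most $1$. So $W_N(\delta)\le\exp(-N^2(\E_D(\h)-C\eps))$, which proves the first inequality.

For the second inequality we modify $h_N$ inside the squares $NB_i$. Any such modification stays within $\delta_0N$ of $h_N$. It suffices to obtain total weight at least $\exp(-r_i^2N^2(\sigma(p_i)+C\eps))$ in each square. If $p_i$ is on the boundary of $[0,1]^2$, then $h_N$ itself has this weight, by Lemma \ref{basic}.

Otherwise let $\ell=N\ell_i(\cdot/N)$. By Lemma \ref{glue} we may keep $h_N$ on the boundary of $NB_i$ and replace it by $\lfloor\ell\rfloor$ on the concentric square of side $(1-\eps)r_iN$. By the definition of $\sigma$, there are arbitrarily large $n$ with $Z_n(p_i,\delta_{p_i})\ge e^{-n^2(\sigma(p_i)+\eps)}$. Fix one, and cut the concentric square into cells of side $\lceil(1+\eps)n\rceil$.

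In the middle of each cell place any height function counted in $Z_n(p_i,\delta_{p_i})$, shifted by an integer so that it is within $\delta_{p_i}n+1$ of $\ell$. Lemma \ref{glue} joins it to $\lfloor\ell\rfloor$ on the boundary of the cell. The vertices outside these $n\times n$ squares make up a fraction $O(\eps)$ of $NB_i$, and each has weight at least $e^{-C}$. Summing over the choices in all cells gives the required weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ldp}]
The rescaled height functions lie in a compact set, so it suffices to estimate the weight of small neighborhoods of each admissible $\h$ with the right boundary values. The upper bound is the first inequality of Proposition \ref{local}.

For the lower bound we need height functions $h_N$ that have exactly the prescribed boundary values and whose rescalings converge to $\h$. Let $A$ be the set of faces with prescribed height, intersected with a large square of side $O(N)$. With $h^\pm$ as in \eqref{ext}, take
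\[
h_N=\max\big(h^-,\min(h^+,\lfloor N\h(\cdot/N)\rfloor)\big).
\]
This has the prescribed values on $A$. Its rescaling converges to $\h$, because $h^--o(N)\le N\h(\cdot/N)\le h^++o(N)$.
\end{proof}

\begin{cor}\label{convex}
The function $\sigma$ is convex and continuous, and part 1 of Theorem \ref{main} holds.
\end{cor}

\begin{proof}
Let $p=(p_1+p_2)/2$ with $p_1\neq p_2$. The function $\ell_p+m^{-1}\operatorname{dist}\big(m(\ell_{p_1}-\ell_p),\Z\big)$ is within $1/m$ of $\ell_p$. It has slopes $p_1$ and $p_2$, each on a part of the unit square whose area tends to $1/2$ as $m\to\infty$. The second inequality of Proposition \ref{local} gives $\sigma(p)\le(\sigma(p_1)+\sigma(p_2))/2$. Being lower semicontinuous, $\sigma$ is convex.

A finite convex function on a polygon is upper semicontinuous, so $\sigma$ is continuous. It is nonnegative and vanishes on the graph of the concave function $j$. Hence it vanishes on the convex hull $\{s\le t\le j(s)\}$ of this graph.
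\end{proof}

\section{The integral equation}\label{secInt}

The kernel $K$ is positive and even, and its integral over the circle is $1$. For $\theta<\pi$ the operator $\K F(\varphi)=\int_{-\theta}^\theta K(\varphi-\psi)F(\psi)d\psi$ therefore has norm less than $1$ on bounded continuous functions. So $g=g_\theta=\sum_{k\ge0}\K^k1$ is well defined. It is even, $2\pi$-periodic and at least $1$. After the substitution $\psi=\theta\xi$, the operator acts on $C[-1,1]$ and depends analytically on $\theta$. Hence $g_\theta(\varphi)$ is real analytic in $(\theta,\varphi)$.

Integrating \eqref{inteq} over the circle gives
\begin{equation}\label{mass}
\int_\theta^{2\pi-\theta}g_\theta(\varphi)\frac{d\varphi}{2\pi}=1.
\end{equation}
Since $g\le1+2\pi\rho\max K$, this forces $\rho\to\infty$ as $\theta\to\pi$. As $\theta\to0$ we have $\rho\to0$ and $g\to1$ uniformly. From \eqref{deff} and \eqref{mass} we obtain
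\begin{equation}\label{limits}
\lim_{\theta\to0}f=\max(\alpha,0),\qquad\lim_{\theta\to\pi}f=\log(1+e^\alpha),\qquad\lim_{\alpha\to-\infty}f_\alpha=0,\qquad\lim_{\alpha\to\infty}f_\alpha=1.
\end{equation}
We set $f(0,\alpha)=\max(\alpha,0)$.

The number $\zeta$ is known as the dressed charge, and identities like the next ones are familiar for the Bose gas \cite{KBI93}.

\begin{prop}\label{pde}
We have $d\rho/d\theta=\zeta^2/\pi$. The function $f$ is real analytic on $(0,\infty)\times\R$ and satisfies
\begin{equation}\label{elliptic}
f_{\rho\rho}+\pi^2\zeta^{-4}f_{\alpha\alpha}=0.
\end{equation}
\end{prop}

\begin{proof}
Write $\langle F,G\rangle=\int_{-\theta}^\theta FG\,d\varphi$, use primes for derivatives in $\varphi$, and put $K_\pm(\varphi)=K(\varphi-\theta)\pm K(\varphi+\theta)$. The symmetry of $\K$ and equation \eqref{inteq} give
\begin{equation}\label{pairings}
\langle g,(1-\K)F\rangle=\langle1,F\rangle,\qquad\langle g,K_+\rangle=2(\zeta-1),\qquad\langle g,K_-'\rangle=-2g'(\theta).
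\end{equation}

Let $F_0$ be a smooth even periodic function that does not depend on $\theta$, and let $F=(1-\K)^{-1}F_0$. Differentiating in $\theta$, we get $(1-\K)\partial_\theta F=F(\theta)K_+$. This has two consequences:
\begin{equation}\label{first}
\zeta\,\partial_\theta F=F(\theta)\,\partial_\theta g,\qquad
\frac d{d\theta}\langle g,F_0\rangle=\frac d{d\theta}\langle1,F\rangle=2F(\theta)+F(\theta)\langle g,K_+\rangle=2\zeta F(\theta).
\end{equation}
Differentiating twice in $\varphi$ and integrating by parts, we get
\[
(1-\K)F''=F_0''-F'(\theta)K_+-F(\theta)K_-'.
\]
Pairing with $g$ and using \eqref{pairings} gives $\langle g,F_0''\rangle=2\big(\zeta F'(\theta)-F(\theta)g'(\theta)\big)$. Together with the first identity in \eqref{first}, this yields
\begin{equation}\label{second}
\frac d{d\theta}\,\frac{F(\theta)}{\zeta}=\frac{\langle g,F_0''\rangle}{2\zeta^2}.
\end{equation}

Taking $F_0=1$ in \eqref{first} gives $d\rho/d\theta=\zeta^2/\pi>0$. So $\theta$ is an analytic function of $\rho$. The function $f$ is analytic because $1-e^{\alpha+\ii\varphi}$ does not vanish on the range of integration.

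Now let $\alpha<0$. The function $\log|1-e^{\alpha+\ii\varphi}|$ has mean zero on the circle, and its convolution with $K$ is $\log|1-qe^{\alpha+\ii\varphi}|$. Integrating \eqref{inteq} against it, we find
\[
f=\frac{\langle g,F_0\rangle}{2\pi},\qquad F_0(\varphi)=\log\left|\frac{1-qe^{\alpha+\ii\varphi}}{1-e^{\alpha+\ii\varphi}}\right|.
\]
By \eqref{first}, $f_\rho=F(\theta)/\zeta$. Since $F_0''=-\partial_\alpha^2F_0$, equation \eqref{second} becomes $\partial_\theta f_\rho=-\pi\zeta^{-2}f_{\alpha\alpha}$. This is \eqref{elliptic} for $\alpha<0$, and it extends to all $\alpha$ by analyticity.
\end{proof}

\section{Free energy of the $q$-boson model}\label{secBoson}

Consider a row of $M\ge2$ boson vertices with rapidity $v$, acting from its bottom edges to its top edges. Let $A(v)$, $B(v)$, $D(v)$ be the operators for which the left and right boundary edges are $(0,0)$, $(1,0)$, $(1,1)$ respectively. The periodic transfer matrix $T(v)=A(v)+D(v)$ preserves the number $n$ of vertical paths. We denote its block with $n$ paths by $T_{M,n}(v)$.

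For $v>0$ this block is nonnegative. It has a positive diagonal, and it moves any one path a step to the right with positive weight. So it is primitive. Let $\Lambda_{M,n}(v)$ be its Perron--Frobenius eigenvalue.

Put $\Theta(\varphi)=2\pi\int_0^\varphi K(\psi)d\psi$, so that $e^{\ii\Theta(\varphi)}=(e^{\ii\varphi}-q)/(1-qe^{\ii\varphi})$. Consider the equations
\begin{equation}\label{bethe}
\Xi(\varphi_i)=2\pi\Big(i-\frac{n+1}2\Big),\qquad\text{where}\quad\Xi(\varphi)=M\varphi+\sum_{k=1}^n\Theta(\varphi-\varphi_k),
\end{equation}
for $i=1,\dots,n$. They describe the critical points of the uniformly convex function
\[
\frac M2\sum_i\varphi_i^2+\sum_{i<k}\int_0^{\varphi_i-\varphi_k}\Theta(\psi)\,d\psi-2\pi\sum_i\Big(i-\frac{n+1}2\Big)\varphi_i.
\]
So they have a unique real solution, which is continuous in $q\in[0,1)$ and satisfies $\varphi_{n+1-i}=-\varphi_i$. The function $\Xi$ is odd and increasing, and $\Xi(\varphi+2\pi)=\Xi(\varphi)+2\pi(M+n)$. We use \eqref{bethe} to define $\varphi_i$ also for $n<i\le n+M$. The $n+M$ points $u_i=e^{\ii\varphi_i}$ are then distinct.

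\begin{prop}\label{eigen}
We have $\Lambda_{M,n}(v)=\prod_{i=n+1}^{n+M}(1-v/u_i)$. This polynomial has nonnegative coefficients.
\end{prop}

\begin{proof}
Applying \eqref{YB} to all $M$ columns shows that the operators $B(u)$ commute, and that
\begin{align*}
A(v)B(u)&=\frac{u-qv}{u-v}B(u)A(v)-\frac{(1-q)v}{u-v}B(v)A(u),\\
D(v)B(u)&=\frac{v-qu}{v-u}B(u)D(v)+\frac{(1-q)v}{u-v}B(v)D(u).
\end{align*}
On the empty state $|0\rangle$ we have $A(v)=1$ and $D(v)=v^M$. Let $\Psi=B(u_1)\cdots B(u_n)|0\rangle$. As usual in the algebraic Bethe ansatz, these relations give $T(v)\Psi=\Lambda(v)\Psi$ with
\[
\Lambda(v)=\prod_{k=1}^n\frac{u_k-qv}{u_k-v}+v^M\prod_{k=1}^n\frac{v-qu_k}{v-u_k},
\]
provided that
\[
\prod_{k\ne i}\frac{u_k-qu_i}{u_k-u_i}=u_i^M\prod_{k\ne i}\frac{u_i-qu_k}{u_i-u_k},\qquad i=1,\dots,n.
\]
This condition says that $e^{\ii\Xi(\varphi_i)}=(-1)^{n+1}$, which holds by \eqref{bethe}.

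The polynomial $\Lambda(v)\prod_{k\le n}(u_k-v)$ has degree $n+M$. At $v=e^{\ii\varphi}$ it equals $\big(1+(-1)^ne^{\ii\Xi(\varphi)}\big)\prod_{k\le n}(u_k-qv)$, so its zeros are $u_1,\dots,u_{n+M}$. Since $\Lambda(0)=1$, the function $\Lambda$ is the product in the statement.

It remains to show that $\Psi$ is positive. Its component with all paths in the first column equals $1$, so $\Psi$ never vanishes.

At $q=0$ we have $\varphi_i=2\pi(i-\frac{n+1}2)/(M+n)$. By the branching rule, the component of $\Psi$ with paths in the columns $M-1\ge\nu_1\ge\dots\ge\nu_n\ge0$ is then the Schur polynomial
\[
s_\nu(u_1,\dots,u_n)=\prod_{i<k}\frac{\sin\big(\pi(\nu_i-\nu_k+k-i)/(M+n)\big)}{\sin\big(\pi(k-i)/(M+n)\big)}>0.
\]

Now fix $v>0$. The number $\Lambda(v)$ is an eigenvalue of $T_{M,n}(v)$ and depends continuously on $q\in[0,1)$. The Perron--Frobenius eigenvalue is simple for all such $q$. So the set of $q$ for which the two coincide is open and closed, and it contains $0$. Hence $\Lambda=\Lambda_{M,n}$ and $\Psi>0$ for every $q$. The coefficients of $\Lambda$ are nonnegative because $\Psi$ does not depend on $v$ and the entries of $T(v)$ are polynomials with nonnegative coefficients.
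\end{proof}

\begin{prop}\label{thermo}
If $M\to\infty$ and $n/M\to\rho\in[0,\infty)$, then $M^{-1}\log\Lambda_{M,n}(e^\alpha)\to f(\rho,\alpha)$ for every $\alpha\in\R$.
\end{prop}

\begin{proof}
The points $\varphi_1,\dots,\varphi_n$ lie in $(-\pi,\pi)$. Along a subsequence, $M^{-1}\sum_{i\le n}\delta_{\varphi_i}$ converges to a measure $\omega$ of mass $\rho$. Then $\Xi/M$ converges locally uniformly to
\[
\xi(\varphi)=\varphi+\int\Theta(\varphi-\psi)\,\omega(d\psi).
\]
All these functions have derivative at least $1$, so their inverses converge too. The limit $\xi$ is odd and satisfies $\xi(\varphi+2\pi)=\xi(\varphi)+2\pi(1+\rho)$. Let $\theta=\xi^{-1}(\pi\rho)$. Then $0\le\theta<\pi$ and $\xi(2\pi-\theta)=\pi\rho+2\pi$.

By \eqref{bethe}, the numbers $\Xi(\varphi_i)/M$ are spaced by $2\pi/M$. In the limit they fill $[-\pi\rho,\pi\rho]$ for $i\le n$, and $[\pi\rho,\pi\rho+2\pi]$ for $i>n$. Therefore $\omega$ has density $\xi'/2\pi$ on $[-\theta,\theta]$. In the same way, $M^{-1}\sum_{i>n}\delta_{\varphi_i}$ converges to the measure with density $\xi'/2\pi$ on $[\theta,2\pi-\theta]$.

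Differentiating the definition of $\xi$ now shows that $\xi'$ solves \eqref{inteq}. So $\xi'=g_\theta$, and $\theta$ is the angle that corresponds to $\rho$. For $\rho=0$ we have $\theta=0$ and $\xi'=1$. The claim follows from Proposition \ref{eigen}, except when $\rho=\alpha=0$, where the logarithm is singular. That case follows from the others, since $\Lambda_{M,n}$ is increasing.
\end{proof}

\begin{cor}\label{strict}
On $(0,\infty)\times\R$ we have $f_{\alpha\alpha}>0$, $f_{\rho\rho}<0$ and $0<f_\rho\le\rho^{-1}\log2$.
\end{cor}

\begin{proof}
The function $\log\Lambda_{M,n}(e^\alpha)$ is convex in $\alpha$, so $f_{\alpha\alpha}\ge0$. The coefficients of \eqref{elliptic} do not depend on $\alpha$, so $f_{\alpha\alpha}$ solves the same elliptic equation. By \eqref{limits} it is not identically zero. The strong maximum principle gives $f_{\alpha\alpha}>0$, and then $f_{\rho\rho}<0$.

Thus $f(\cdot,\alpha)$ is strictly concave. By \eqref{limits} it is bounded, and $f(\infty,\alpha)-f(0,\alpha)\le\log2$. This gives the bounds on $f_\rho$.
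\end{proof}

\section{Maxwell relation}\label{secMaxwell}

We now read the lattice by columns. Take $N$ rows of rapidity $x>0$ and, above them, $N'\ge1$ rows of rapidity $y>0$. Close each column into a circle. Mark one vertical edge of the circle, and give it an extra weight $w^m$ when it carries $m$ paths.

Let $\bC$ be the matrix of a boson column, and let $\bS$ be the matrix of a six vertex column of rapidity $y$. Thus $\bS$ has weights $R_{x/y}$ in the first $N$ rows and $R_1$ in the others. The first index of each matrix is the state of the left edges, and the second is the state of the right edges. Both matrices preserve the number $k$ of occupied horizontal edges, and we denote their blocks by $\bC_k$ and $\bS_k$.

An entry of $\bC_k$ is a series over the number $m$ of paths on the marked edge. It converges for $0<w<1$, and its terms are positive for large $m$. So all entries of $\bC_k$ are positive. Let $\lambda_k$ be its Perron--Frobenius eigenvalue.

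For $x/y=z>1$ the matrix $\bS_k$ is nonnegative. Each of its rows has a positive entry: the vertical edge above a vertex $R_1$ is determined by the left edge, and starting there we can fill in the column. Hence the spectral radius $\mu_k$ of $\bS_k$ is positive.

\begin{prop}\label{maxwell}
For $x/y>1$ and $0<w<1$,
\[
N'\,\frac{\partial\log\mu_k}{\partial\log w}=\frac{\partial\log\lambda_k}{\partial\log y}.
\]
\end{prop}

\begin{proof}
We first show that $\bC_k$ and $\bS_k$ commute. Let $L_y$ act on the boson line together with the six vertex column. It preserves the total number $m$ of paths on these two lines. Its block with $m=0$ equals $1$. Its block with $m\ge1$ is a $2\times2$ matrix of determinant $y-y(1-q^m)=yq^m\ne0$.

For a row of rapidity $v$, equation \eqref{YB} says that $L_y$ conjugates $L_vR_{v/y}$ into $R_{v/y}L_v$. That is, it exchanges the order in which the row meets the two columns. It also commutes with $w^m$. Multiply over all rows, and fix left and right states with $k$ occupied edges each. We obtain two operators on the pair of vertical lines that preserve $m$ and are conjugate on each block. So their traces on each block agree. Summing over $m$ gives $\bC_k\bS_k=\bS_k\bC_k$.

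Let $\psi$ and $\psi'$ be the left and right Perron--Frobenius vectors of $\bC_k$, normalized by $\psi\psi'=1$. They can be chosen to depend smoothly on $w$ and $y$. Since $\lambda_k$ is simple, they are also eigenvectors of $\bS_k$. Since they are positive, the eigenvalue is $\mu_k$. Therefore
\begin{equation}\label{HF}
\partial_w\mu_k=\psi\,(\partial_w\bS_k)\,\psi',\qquad\partial_y\lambda_k=\psi\,(\partial_y\bC_k)\,\psi'.
\end{equation}

Let $\mathbf n_i$ be the diagonal matrix that records whether the edge in row $i$ is occupied, and put $\tau_i=\psi\,\mathbf n_i\,\psi'$. A weight $L_y$ contains a factor $y$ exactly when its right edge is occupied. So $y\partial_y\bC_k=\bC_k\sum_{i>N}\mathbf n_i$, and \eqref{HF} gives
\[
\frac{\partial\log\lambda_k}{\partial\log y}=\sum_{i=N+1}^{N+N'}\tau_i.
\]

Moving the marked edge across a row conjugates $\bC_k$ and $\bS_k$ by the same diagonal matrix. This changes neither the eigenvalues nor the numbers $\tau_i$. Given $i>N$, we may therefore place the marked edge directly below row $i$. The vertex of $\bS$ in that row has weights $R_1$, so its right edge repeats the marked edge. Hence $w\partial_w\bS_k=\bS_k\mathbf n_i$, and \eqref{HF} gives $\partial\log\mu_k/\partial\log w=\tau_i$. Summing over $i>N$ finishes the proof.
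\end{proof}

\section{Formula for the surface tension}\label{secProof}

We pass to the limit on both sides of the Maxwell relation. Throughout this section
\[
N'=rN\ \text{ with }r\in\{1,2\},\qquad w=e^{VN},\qquad x=e^\beta,\qquad y=e^\alpha.
\]
The logarithm of a spectral radius is the limit of $M^{-1}$ times the logarithm of the sum of the entries of the $M$th power. It follows that $\log\mu_k$ is convex in $V$, and that $\log\lambda_k$ is convex in $(\alpha,\beta)$.

\begin{lem}\label{limC}
For $V<0$ and all real $\alpha,\beta$,
\[
\lim_{N\to\infty}N^{-1}\log\max_k\lambda_k=G(\alpha,\beta):=\max_{\rho\ge0}\big(V\rho+f(\rho,\beta)+rf(\rho,\alpha)\big).
\]
\end{lem}

\begin{proof}
Write $\lambda=\max_k\lambda_k$. Computing the partition function of a torus with $M$ boson columns in two ways gives
\begin{equation}\label{twoways}
\tr\bC^M=\sum_{n\ge0}w^n\tr\big(T_{M,n}(y)^{rN}\,T_{M,n}(x)^N\big).
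\end{equation}

Fix $M$ and $n$. The left side is at most $2^{3N}\lambda^M$. By the Perron--Frobenius theorem, the $n$th trace on the right, divided by $\Lambda_{M,n}(y)^{rN}\Lambda_{M,n}(x)^N$, has a positive limit as $N\to\infty$. Hence
\[
\liminf_{N\to\infty}\frac{\log\lambda}N\ge\frac{Vn+\log\Lambda_{M,n}(x)+r\log\Lambda_{M,n}(y)-3\log2}M.
\]
Letting $M\to\infty$ with $n/M\to\rho$ and using Proposition \ref{thermo}, we get the lower bound.

For the upper bound fix $N$ with $2w<1$, and use $\lambda=\lim_{M}(\tr\bC^M)^{1/M}$. The matrices $T_{M,n}(x)$ and $T_{M,n}(y)$ have size at most $2^{n+M}$ and share the positive eigenvector $\Psi$. So the $n$th term of \eqref{twoways} is at most
\[
2^M(2w)^n\Lambda_{M,n}(y)^{rN}\Lambda_{M,n}(x)^N.
\]
Proposition \ref{eigen} gives $\Lambda_{M,n}(v)\le(1+v)^M$, so the terms with large $n/M$ are negligible. Proposition \ref{thermo} applies to the largest of the remaining $O(M)$ terms. We obtain
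\[
\frac{\log\lambda}N\le\frac{\log2}N+\max_{\rho\ge0}\Big(\Big(V+\frac{\log2}N\Big)\rho+f(\rho,\beta)+rf(\rho,\alpha)\Big).
\]
Since $f$ is bounded in $\rho$ and $V<0$, the right side tends to $G(\alpha,\beta)$.
\end{proof}

\begin{lem}\label{limS}
Let $x/y=z$ and $k/N\to\kappa\in(0,1+r)$. Then for every real $V$,
\[
\lim_{N\to\infty}N^{-1}\log\mu_k=\Phi(V):=\max\big\{Vs-\sigma(s,t):\ (s,t)\in[0,1]^2,\ t+rs=\kappa\big\}.
\]
\end{lem}

\begin{proof}
Consider a configuration counted in $\bS_k^M$, and cut the cylinder below the first row. Its height function satisfies $h(X,N+N')=h(X,0)+k$. In the upper $N'$ rows all vertices have weights $R_1$. There the configuration has weight $1$, it is determined by its incoming edges, and $h(X+1,Y+1)=h(X,Y)$. Therefore
\begin{equation}\label{helix}
h(X-N',N)=h(X,0)+k,\qquad N'\le X\le M.
\end{equation}

For the upper bound take $M=mN$ with $m$ large, and bound $\mu_k^M$ by the sum of all entries of $\bS_k^M$. Let $(s,t)$ be the mean slope of a configuration on $[0,M]\times[0,N]$. The numbers of paths crossing any two horizontal lines differ by at most $3N$. So the marked edges contribute $\exp\big(VNM(s+O(1/m))\big)$. Averaging \eqref{helix} over $X$ gives $t+rs=k/N+O(1/m)$.

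Apply the first inequality of Proposition \ref{local} to $D=(0,m)\times(0,1)$, together with compactness and Jensen's inequality. This gives
\[
\limsup_{N\to\infty}\frac{\log\mu_k}N\le\max\big\{Vs-\sigma(s,t):\ |t+rs-\kappa|\le C/m\big\}+\frac{C|V|}m.
\]
The right side tends to $\Phi(V)$ as $m\to\infty$, because $\sigma$ is continuous.

For the lower bound take $M=N$, and let $(s,t)\in(0,1)^2$ satisfy $t+rs=\kappa$. Put $n=\lfloor sN\rfloor$ and
\[
h_N(X,Y)=\left\lfloor-\frac nNX+\frac{k-rn}NY\right\rfloor,\qquad0\le Y\le N.
\]
For large $N$ this is a height function. It satisfies $h_N(X+N,Y)=h_N(X,Y)-n$, and it satisfies \eqref{helix} for all $X$. Extended along diagonals to the upper rows, it gives a configuration counted in $\tr\bS_k^N$. So does every modification of it inside $(0,N)^2$. The second inequality of Proposition \ref{local} yields
\[
2^{3N}\mu_k^N\ge\tr\bS_k^N\ge\exp\big(N^2(Vs-\sigma(s,t)-o(1))\big).
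\]
Such points $(s,t)$ are dense in the segment that defines $\Phi$, so the lemma follows.
\end{proof}

\begin{prop}\label{grad}
Let $\rho>0$ and $\alpha\in\R$, and define $(s,t)$ by \eqref{slopes}. If $\sigma$ is differentiable at $(s,t)$, then \eqref{gradient} holds.
\end{prop}

\begin{proof}
By \eqref{limits} and Corollary \ref{strict} we have $(s,t)\in(0,1)^2$. Put $\beta=\alpha+\gamma$ and
\[
V=-f_\rho(\rho,\beta)-rf_\rho(\rho,\alpha)<0.
\]
By strict concavity, $\rho$ is the only maximizer in the definition of $G(\alpha,\beta)$. So, with $V$ fixed, $G$ is differentiable at $(\alpha,\beta)$, and $G_\alpha=rs$, $G_\beta=t$.

For each $N$ choose $k=k_N$ that maximizes $\lambda_k$ at this point. The gradient of $N^{-1}\log\lambda_{k_N}$ is then a subgradient of the convex function $N^{-1}\log\max_k\lambda_k$. By Lemma \ref{limC} it converges to the gradient of $G$:
\[
N^{-1}\partial_\alpha\log\lambda_{k_N}\to rs,\qquad N^{-1}\partial_\beta\log\lambda_{k_N}\to t.
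\]
The matrix $\bC_k$ is homogeneous of degree $k$ in $(x,y)$. Adding the two limits gives $k_N/N\to\kappa:=t+rs$.

By Proposition \ref{maxwell}, the first limit says that $N^{-1}\partial_V\log\mu_{k_N}\to s$. By Lemma \ref{limS} and convexity, $s$ is a subgradient of $\Phi$ at $V$. Now $\Phi$ is the Legendre transform of the continuous convex function $s'\mapsto\sigma(s',\kappa-rs')$. Hence $V$ is a subgradient of this function at $s$. Since $\sigma$ is differentiable at $(s,t)$, we conclude that
\[
\sigma_s(s,t)-r\sigma_t(s,t)=-f_\rho(\rho,\alpha+\gamma)-rf_\rho(\rho,\alpha).
\]
This holds for $r=1$ and for $r=2$, and the two equations together are \eqref{gradient}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Corollary \ref{convex}, it remains to prove parts 2 and 3.

\emph{Step 1: the Jacobian is positive.} Write $\tilde f(\rho,\alpha)=f(\rho,\alpha+\gamma)$ and $Q=f_{\rho\alpha}/f_{\alpha\alpha}$. The Jacobian of \eqref{slopes} is
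\[
J=f_{\rho\alpha}\tilde f_{\alpha\alpha}-f_{\alpha\alpha}\tilde f_{\rho\alpha}=f_{\alpha\alpha}\tilde f_{\alpha\alpha}\big(Q(\rho,\alpha)-Q(\rho,\alpha+\gamma)\big).
\]
Near a point with $J\ne0$, the map \eqref{slopes} is an analytic diffeomorphism onto an open set. On this set $\sigma$ is locally Lipschitz. By Proposition \ref{grad}, its gradient agrees almost everywhere with an analytic function. So $\sigma$ is analytic there, and \eqref{gradient} holds at every point. Using \eqref{elliptic}, we find that the Hessian of $\sigma$, as a quadratic form, is
\begin{equation}\label{hess}
d\sigma_s\,ds+d\sigma_t\,dt=-d\tilde f_\rho\,df_\alpha+df_\rho\,d\tilde f_\alpha=J\,\big(\pi^2\zeta^{-4}d\rho^2+d\alpha^2\big).
\end{equation}
Since $\sigma$ is convex, $J$ cannot be negative.

This holds for every $z>1$, while $f$ does not depend on $z$. Hence the analytic function $Q(\rho,\cdot)$ is nonincreasing, so it is either strictly decreasing or constant.

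From \eqref{deff} and \eqref{mass} we get $f(\rho,\alpha)=\alpha+f(\rho,-\alpha)$. So $Q(\rho,\cdot)$ is odd. If it were constant it would vanish, and $f_\rho(\rho,\cdot)$ would be constant. But $f_\rho>0$ by Corollary \ref{strict}, while \eqref{deff} gives $f_\rho\to0$ as $\alpha\to-\infty$. Therefore $Q(\rho,\cdot)$ is strictly decreasing, and $J>0$ everywhere.

\emph{Step 2: the map is a bijection onto $\LL$.} For fixed $\rho$, the map $\alpha\mapsto s$ is an increasing bijection from $\R$ to $(0,1)$. So we may use $(\rho,s)$ as coordinates. In them, $\partial t/\partial\rho=-J/f_{\alpha\alpha}<0$.

Fix $s$. By convexity in $\alpha$, the first two limits in \eqref{limits} may be differentiated wherever the limit is smooth, and the derivatives converge locally uniformly. As $\rho\to0$ we get $\alpha\to0$, and hence $t\to1$. As $\rho\to\infty$ we get $e^\alpha\to s/(1-s)$, and hence $t\to j(s)$. Thus $\rho\mapsto t$ is a bijection from $(0,\infty)$ onto $(j(s),1)$. Together with Step 1, this shows that \eqref{slopes} is a diffeomorphism onto $\LL$ and that \eqref{gradient} holds on all of $\LL$.

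\emph{Step 3: conclusion.} At fixed $\alpha$ we have $d\sigma/d\rho=-\tilde f_\rho f_{\rho\alpha}+f_\rho\tilde f_{\rho\alpha}$. As $\rho\to\infty$, the point $(s,t)$ tends to the graph of $j$, where $\sigma=0$. This proves \eqref{value}. By \eqref{hess}, the Hessian is positive definite. Its determinant in the coordinates $(s,t)$ is $J^2\pi^2\zeta^{-4}/J^2=\pi^2/\zeta^4$.
\end{proof}

\section{Phase diagram}\label{secPhase}

Let $\LL'$ be the reflection of $\LL$ in the diagonal. The \emph{lens} is the open set $\{t<j(s),\ s<j(t)\}$, which lies between $\LL$ and $\LL'$.

\subsection{Free energy in external fields}
Let $Z_N^{\rm tor}(V,H)$ be the sum, over all configurations on the $N\times N$ torus, of the S6V weight multiplied by $e^{Vn_{\rm v}+Hn_{\rm h}}$. By Section \ref{secFerro}, this is the partition function of a general ferroelectric model in external fields.

\begin{cor}\label{free}
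The limit $\mathcal F(V,H)=\lim_NN^{-2}\log Z^{\rm tor}_N(V,H)$ exists and satisfies
\[
\mathcal F(V,H)=\mathcal F(H-\log q,\,V+\log q).
\]
On the open set
\[
\mathcal U=\big\{\big(-f_\rho(\rho,\alpha+\gamma),\,f_\rho(\rho,\alpha)\big):\ \rho>0,\ \alpha\in\R\big\}
\]
it is real analytic and equals $Vs+Ht-\sigma(s,t)$, with $s,t,\sigma$ given by \eqref{slopes} and \eqref{value}. Outside $\mathcal U$ and its image under the above symmetry,
\[
\mathcal F(V,H)=\max\big(0,\ V+\log b_1,\ H+\log b_2,\ V+H\big).
\]
The subdifferential of $\mathcal F$ at the origin is the two-dimensional set $\{s\le t\le j(s)\}$, so the origin is a conical point.
\end{cor}

\begin{proof}
Proposition \ref{local} gives
\begin{equation}\label{legendre}
\mathcal F(V,H)=\max_{(s,t)\in[0,1]^2}\big(Vs+Ht-\sigma(s,t)\big).
\end{equation}
For the upper bound, drop the periodicity and use compactness and Jensen's inequality. For the lower bound, use the boundary values of $\lfloor\ell_p\rfloor$ with $p\in N^{-1}\Z^2$, which are periodic. Theorem \ref{main} now gives the symmetry and the statement about $\mathcal U=\nabla\sigma(\LL)$. The subdifferential at the origin is the zero set of $\sigma$, which is $\{s\le t\le j(s)\}$ by Theorem \ref{main} and \eqref{frozen}.

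For the remaining fields, a maximizer $p$ in \eqref{legendre} lies outside $\LL\cup\LL'$. We claim that a corner of the square is also a maximizer. If $p$ is on a side of the square or on the diagonal, this holds because $\sigma$ is affine on that segment.

Otherwise we may assume, by symmetry, that $p=(s,t)$ satisfies $0<s<t\le j(s)<1$. On $\LL$ we have $|\nabla\sigma|\le2/\rho$ by Corollary \ref{strict}, and $\rho\to\infty$ near an interior point of the graph of $j$. So $\sigma$ is differentiable at $p$ with zero gradient. Then $V=H=0$, and $(0,0)$ is a maximizer. The values at the corners are given by \eqref{frozen}.
\end{proof}

\subsection{The conical point}

\begin{cor}
For fixed $s\in(0,1)$, with $j=j(s)$,
\[
\sigma(s,j+u)\sim\frac{2\sqrt3}{5\pi}\,\frac{s(1-s)}{\big(j(1-j)(j-s)\big)^{3/2}}\;u^{5/2}\qquad\text{as }u\downarrow0.
\]
\end{cor}

\begin{proof}
Let $\delta=\pi-\theta$ and $f^\infty(\alpha)=\log(1+e^\alpha)$. As $u\downarrow0$ we have $\delta\to0$, and $\alpha$ stays bounded. Since $|K'|\le CK$, we have $|g'|\le Cg$. By \eqref{mass}, it follows that $g=(\pi/\delta)(1+O(\delta))$ on $[\pi-\delta,\pi+\delta]$. In particular $\zeta\sim\pi/\delta$. Since $g$ is symmetric about $\pi$,
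\[
f=\int_{-\delta}^\delta f^\infty(\alpha+\ii\psi)\,g(\pi+\psi)\frac{d\psi}{2\pi}=f^\infty-\frac{\delta^2}6f^\infty_{\alpha\alpha}+O(\delta^3),
\]
and the same expansion holds for the derivatives in $\alpha$. Therefore
\[
\log\frac{f_\alpha}{1-f_\alpha}=\alpha-\frac{\delta^2}6(1-2f^\infty_\alpha)+O(\delta^3).
\]
We apply this at $\alpha$ and at $\alpha+\gamma$, and use $j/(1-j)=e^\gamma s/(1-s)$. This gives $u\sim j(1-j)(j-s)\delta^2/3$.

On the other hand, $\partial_\theta f_\rho=-\pi\zeta^{-2}f_{\alpha\alpha}$, and $f_\rho\to0$ as $\theta\to\pi$. So $\sigma_t=f_\rho\sim s(1-s)\delta^3/(3\pi)$. It remains to eliminate $\delta$ and integrate in $u$.
\end{proof}

\begin{rem}
The exponent $5/2$ and the constant $2\sqrt3/(5\pi)$ are those found by Derrida--Lebowitz \cite{DL98} for large currents of the totally asymmetric exclusion process on a ring. This is the agreement predicted by KPZ universality.
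\end{rem}

\subsection{Pure phases}
A \emph{pure phase} is a translation invariant ergodic Gibbs measure on configurations in the plane. Its slope is the pair of probabilities that a vertical and a horizontal edge are occupied. Aggarwal \cite{Agg22} proved that no pure phase has its slope in the lens, and that there is exactly one for each slope on the boundary of the lens.

\begin{cor}
A pure phase of slope $p\in[0,1]^2$ exists if and only if $p$ is not in the lens.
\end{cor}

\begin{proof}
If $p$ is on a side of the square, make all edges in one direction empty or full, and occupy whole lines in the other direction independently. This measure is ergodic. It is Gibbs because the configuration in a rectangle is determined by its boundary. By \cite{Agg22}, it remains to treat $p\in\LL\cup\LL'$.

Let $(V,H)=\nabla\sigma(p)$. The configurations form a subshift of finite type, and the weights with fields $(V,H)$ define a finite range interaction. The proof of \eqref{legendre} shows that its pressure is $\mathcal F(V,H)$. For such a system an ergodic equilibrium state exists, every equilibrium state is tangent to the pressure, and every equilibrium state is a Gibbs measure \cite[Chapters 3 and 4]{Rue04}.

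The slope of an equilibrium state is thus a subgradient of $\mathcal F$ at $(V,H)$, that is, a maximizer in \eqref{legendre}. The Hessian of $\sigma$ at $p$ is positive definite, so $p$ is the only maximizer. Finally, the fields do not affect the Gibbs property, because the boundary of a rectangle determines $n_{\rm v}$ and $n_{\rm h}$ inside it.
\end{proof}

We do not address the uniqueness of the pure phases with slopes in $\LL\cup\LL'$.

\begin{thebibliography}{DKKMT22}

\bibitem[Agg20]{Agg20} A. Aggarwal, \emph{Limit shapes and local statistics for the stochastic six-vertex model}, Comm. Math. Phys. 376 (2020).

\bibitem[Agg22]{Agg22} A. Aggarwal, \emph{Nonexistence and uniqueness for pure states of ferroelectric six-vertex models}, Proc. London Math. Soc. 124 (2022).

\bibitem[ACH24]{ACH24} A. Aggarwal, I. Corwin, M. Hegde, \emph{Scaling limit of the colored ASEP and stochastic six-vertex models}, {\tt arXiv:2403.01341}.

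\bibitem[BLZ99]{BLZ99} V. Bazhanov, S. Lukyanov, A. Zamolodchikov, \emph{Integrable structure of conformal field theory III. The Yang--Baxter relation}, Comm. Math. Phys. 200 (1999).

\bibitem[BIK98]{BIK98} N. Bogoliubov, A. Izergin, N. Kitanine, \emph{Correlation functions for a strongly correlated boson system}, Nuclear Phys. B 516 (1998).

\bibitem[BBW16]{BBW16} A. Borodin, A. Bufetov, M. Wheeler, \emph{Between the stochastic six vertex model and Hall--Littlewood processes}, {\tt arXiv:1611.09486}.

\bibitem[BCG16]{BCG16} A. Borodin, I. Corwin, V. Gorin, \emph{Stochastic six-vertex model}, Duke Math. J. 165 (2016).

\bibitem[Buf26]{Buf26} A. Bufetov, \emph{Limit shape for domain-wall six-vertex model}, {\tt arXiv:2609.20576}.

\bibitem[BK20]{BK20} A. Bufetov, S. Korotkikh, \emph{Observables of stochastic colored vertex models and local relation}, Comm. Math. Phys. 386 (2021); arXiv preprint, November 2020.

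\bibitem[BO26]{BO26} A. Bufetov, E. Obukhov, \emph{The limit shape of uniform alternating sign matrices}, {\tt arXiv:2612.02173}.

\bibitem[BS95]{BS95} D. J. Bukman, J. D. Shore, \emph{The conical point in the ferroelectric six-vertex model}, J. Stat. Phys. 78 (1995).

\bibitem[CKP01]{CKP01} H. Cohn, R. Kenyon, J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001).

\bibitem[DLM24]{DLM24} S. Das, Y. Liao, M. Mucciconi, \emph{Lower tail large deviations of the stochastic six vertex model}, {\tt arXiv:2407.08530}.

\bibitem[DL98]{DL98} B. Derrida, J. L. Lebowitz, \emph{Exact large deviation function in the asymmetric exclusion process}, Phys. Rev. Lett. 80 (1998).

\bibitem[vD06]{vD06} J. F. van Diejen, \emph{Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle}, Comm. Math. Phys. 267 (2006).

\bibitem[Dor93]{Dor93} T. C. Dorlas, \emph{Orthogonality and completeness of the Bethe ansatz eigenstates of the nonlinear Schr\"odinger model}, Comm. Math. Phys. 154 (1993).

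\bibitem[DKKMT22]{DKKMT22} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, \emph{On the six-vertex model's free energy}, Comm. Math. Phys. 395 (2022).

\bibitem[dGKW21]{dGKW21} J. de Gier, R. Kenyon, S. Watson, \emph{Limit shapes for the asymmetric five vertex model}, Comm. Math. Phys. 385 (2021).

\bibitem[GS92]{GS92} L.-H. Gwa, H. Spohn, \emph{Six-vertex model, roughened surfaces, and an asymmetric spin Hamiltonian}, Phys. Rev. Lett. 68 (1992).

\bibitem[KBI93]{KBI93} V. Korepin, N. Bogoliubov, A. Izergin, \emph{Quantum inverse scattering method and correlation functions}, Cambridge University Press, 1993.

\bibitem[Kor13]{Kor13} C. Korff, \emph{Cylindric versions of specialised Macdonald functions and a deformed Verlinde algebra}, Comm. Math. Phys. 318 (2013).

\bibitem[LT24]{LT24} P. Lammers, M. Tassy, \emph{Macroscopic behavior of Lipschitz random surfaces}, Probab. Math. Phys. 5 (2024).

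\bibitem[Lie67]{Lie67} E. H. Lieb, \emph{Exact solution of the two-dimensional Slater KDP model of a ferroelectric}, Phys. Rev. Lett. 19 (1967).

\bibitem[NK96]{NK96} J. D. Noh, D. Kim, \emph{Finite-size scaling and the toroidal partition function of the critical asymmetric six-vertex model}, Phys. Rev. E 53 (1996).

\bibitem[Nol92]{Nol92} I. M. Nolden, \emph{The asymmetric six-vertex model}, J. Stat. Phys. 67 (1992).

\bibitem[RS17]{RS17} N. Reshetikhin, A. Sridhar, \emph{Integrability of limit shapes of the six vertex model}, Comm. Math. Phys. 356 (2017).

\bibitem[Rue04]{Rue04} D. Ruelle, \emph{Thermodynamic formalism}, second edition, Cambridge University Press, 2004.

\bibitem[She05]{She05} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem[SYY67]{SYY67} B. Sutherland, C. N. Yang, C. P. Yang, \emph{Exact solution of a model of two-dimensional ferroelectrics in an arbitrary external electric field}, Phys. Rev. Lett. 19 (1967).

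\bibitem[Tsi06]{Tsi06} N. Tsilevich, \emph{Quantum inverse scattering method for the $q$-boson model and symmetric functions}, Funct. Anal. Appl. 40 (2006).

\bibitem[YY69]{YY69} C. N. Yang, C. P. Yang, \emph{Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction}, J. Math. Phys. 10 (1969).

\end{thebibliography}
\end{document}
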